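\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\begin{document}

\title{\bf The 120-Cap Problem on the 3-Sphere and the Maximum of Gaussian Vectors of Rank Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that, for every radius, 120 congruent caps cover the largest part of the three-dimensional sphere when their centers are the vertices of a regular 600-cell. This carries the icosahedral case of Fejes T\'oth's moment theorem one dimension higher. It follows that the Gram matrix of the 600-cell gives the stochastically largest maximum among all centered Gaussian vectors with 120 coordinates, unit variances and rank at most four. It also follows that the 600-cell has the largest mean width among polytopes with at most 120 vertices in the four-dimensional unit ball.
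\end{abstract}

\section{Introduction and main results}

Extremal problems for Gaussian maxima have advanced quickly in recent years. Consider centered Gaussian vectors with $N$ coordinates of unit variance. Sun, Hu and Lan \cite{SHL} showed that for $N=4$ the expected maximum is largest when the covariance is the Gram matrix of a regular simplex. Mulgund \cite{M1} proved this for every $N$ (see also Su, Yang, Xu and I \cite{Su} for the equality cases), and then obtained the comparison in stochastic order \cite{M2}. These theorems are sharp only if the covariance may have rank $N-1$. When the rank is limited to $d<N-1$, the simplex is no longer available. Finding the sharp bound in that case is an open problem \cite[Problem 7.2]{M2}.

Behind this problem lies an older geometric one: where should $N$ congruent caps be placed on $S^{d-1}$ so as to cover as much as possible? Jin, Li, Tan and Wang \cite{JLTW} recently answered this for $N\le d+1$. On $S^2$, the moment theorem of Fejes T\'oth \cite{FT} shows that the tetrahedron, the octahedron and the icosahedron are optimal for all radii. Its proof rests on Euler's formula, which bounds the average number of sides of a Voronoi cell. No such bound exists on $S^3$.

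The analogue of the icosahedron in $\mathbb R^4$ is the regular 600-cell, which has 120 vertices. B\"or\"oczky \cite{Bo} proved that these vertices form an optimal packing, and Andreev \cite{An} gave a second proof. Cohn and Kumar \cite{CK} proved that they minimize the energy for every completely monotonic potential of the squared distance. These results concern pairwise distances, and they do not determine the largest volume of a union of overlapping caps. We have found no solution of the cap problem for 120 caps in the literature.

In this paper we solve it. Let $\cW\subset S^3$ be the vertex set of a regular 600-cell. For a finite set $\cV\subset S^3$, let $U_r(\cV)$ be the volume of the set of points at spherical distance greater than $r$ from $\cV$. The caps about $\cW$ have disjoint interiors for $r\le\pi/10$. They cover $S^3$ for $r\ge r_0$, where $\sin r_0=\sqrt{3/2}\,\sin(\pi/10)$.

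\begin{thm}\label{main}
If $\cV\subset S^3$ has at most $120$ points, then $U_r(\cV)\ge U_r(\cW)$ for every $r$. For $\pi/10<r<r_0$, equality holds only if $\cV$ is congruent to $\cW$.
\end{thm}

Theorem \ref{main} settles the rank-restricted Gaussian problem for $(d,N)=(4,120)$ and the corresponding mean width problem.

\begin{thm}\label{gauss}
Let $X=(X_1,\dots,X_{120})$ be a centered Gaussian vector with unit variances whose covariance has rank at most $4$. Let $X^*$ be centered Gaussian with covariance the Gram matrix of $\cW$. Then
$$\mathbb P\{\max_iX_i>a\}\le \mathbb P\{\max_iX^*_i>a\},\qquad a\in\mathbb R.$$
The inequality is strict for all $a>0$ unless $X$ and $X^*$ have the same law up to a permutation of coordinates.
\end{thm}

\begin{thm}\label{width}
The inscribed regular 600-cell is, up to congruence, the only polytope of maximal mean width among polytopes with at most $120$ vertices in the unit ball of $\mathbb R^4$.
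\end{thm}

Our method resembles in part that of \cite{SHL}. There the expected maximum is written as a sum over the edges of a tetrahedron, each edge being weighted by the measure of the set on which two coordinates tie for the maximum. A second differentiation brings in the sets on which three and four coordinates tie. The problem is finally reduced to the monotonicity of one special function. We develop a weighted form of the edge formula for any number of vertices, and divergence identities that pass from edges to triangles and from triangles to tetrahedra. Between two passages we replace the integrand by a minorant that is exact for the regular simplex. The resulting inequalities take the place of Euler's formula, and they reduce to monotonicity properties of two functions $H$ and $h$ of one variable. The underlying decomposition is a signed form of the one used by Rogers \cite{Ro}, and the comparison of vertex angles with volume goes back to Coxeter, Few and Rogers \cite{CFR}.

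The paper is arranged as follows. Section 2 contains the summation formulas, and Section 3 introduces the functions to which they are applied. In Section 4 we prove Theorems \ref{main}--\ref{width}, using the properties of $H$ and $h$ that are established in Section 5. Section 6 contains some remarks. The numerical constants that we need are values of elementary functions, and they are listed in the Appendix, Section 7.

\section{Summation formulas over the faces}

Put $K=\frac16\sin^2\frac{\pi}{10}$. For $0\le x<1/K$ define
$$c(x)=\sqrt{1-Kx},\qquad w=\frac1c,\qquad \varepsilon=\frac{w'}{w}=\frac{K}{2c^2},\qquad V(x)=\frac32\int_0^x\sqrt y\,w(y)\,dy .$$
We record a spherical distance $\rho<\pi/2$ by the number $x=\sin^2\rho/K$. A cap of radius $\rho$ then has volume $\frac{4\pi}3K^{3/2}V(x)$. The radii $\pi/10$ and $r_0$ correspond to $x=6$ and $x=9$.

Call a finite set $\cV\subset S^3$ \emph{admissible} if its convex hull is simplicial and contains $0$ in its interior. We identify a $j$-dimensional face $\sigma$ of the hull with its $j+1$ vertices. Let $o_\sigma=\sum_{v\in\sigma}\gamma^\sigma_vv$, where $\sum_v\gamma_v^\sigma=1$, be the circumcenter of $\sigma$ in its affine hull. The numbers $\gamma_v^\sigma$ may be negative. Let $D_\sigma^2$ be the Gram determinant of $\sigma$, and put
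$$R_\sigma=\frac{1-|o_\sigma|^2}{K},\qquad P_\sigma=\frac1{K(j+1)^2}\sum_{\{v,v'\}\subset\sigma}|v-v'|^2 .$$
Thus $KR_\sigma$ is the squared circumradius, and $KP_\sigma$ is the mean squared distance of the vertices from their centroid. Hence $P_\sigma\le R_\sigma$, with equality for edges. For $\cW$ we have $P_\sigma=R_\sigma=6,8,9$ when $j=1,2,3$. Since $\sum_v\gamma_v^\tau|v-v'|^2=2KR_\tau$ for every $v'\in\tau$, we get
\begin{equation}\label{bary}
\sum_{v\in\tau}\gamma_v^\tau P_{\tau\setminus v}=
\begin{cases}(9P_\tau-6R_\tau)/4&\text{if $\tau$ is a triangle},\\ (16P_\tau-8R_\tau)/9&\text{if $\tau$ is a tetrahedron}.\end{cases}
\end{equation}

The face of the polar polytope that corresponds to $\sigma$ is
$$F_\sigma=\{y\in\mathbb R^4:\langle y,v\rangle=1\text{ for }v\in\sigma,\ \langle y,v\rangle\le1\text{ for }v\in\cV\}.$$
It has dimension $3-j$. For $y\in F_\sigma$, define $x=x(y)$ by $c(x)=1/|y|$. Then $x$ records the distance from $y/|y|$ to $\cV$, and $x\ge R_\sigma$. Set
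$$I_j[f]=\sum_{\dim\sigma=j}\frac{D_\sigma}{c(R_\sigma)^2}\int_{F_\sigma}c(x)^{5-j}f(\sigma,x)\,dy ,$$
where the integral is an evaluation if $j=3$. Each $I_j$ is a positive linear functional.

\begin{lem}\label{div}
Let $\cV$ be admissible, $j\in\{1,2\}$ and $n=3-j$. If each $g(\sigma,\cdot)$ is locally Lipschitz, then
$$I_j\big[ng+2(x-R_\sigma)\partial_xg\big]=I_{j+1}\Big[w(x)\sum_{v\in\tau}\gamma_v^\tau\, g(\tau\setminus v,x)\Big].$$
If $j=1$ and $g(\sigma,\cdot)$ also has a downward jump at $x=9$, the formula holds with $\ge$.
\end{lem}

\begin{proof}
The point of the affine hull of $F_\sigma$ nearest to $0$ is $z_\sigma=o_\sigma/c(R_\sigma)^2$. From $Kx=1-|y|^{-2}$ we obtain $\langle y-z_\sigma,\nabla x\rangle=2c(x)^2(x-R_\sigma)/c(R_\sigma)^2$. So the field $c(x)^ng\cdot(y-z_\sigma)$ on $F_\sigma$ has divergence
$$c(R_\sigma)^{-2}c(x)^{n+2}\big(ng+2(x-R_\sigma)\partial_xg\big).$$
The facets of $F_\sigma$ are the sets $F_\tau$ with $\tau=\sigma\cup\{v\}$ a face. The outer unit normal $\mathbf n$ of $F_\tau$ points along the component of $v$ orthogonal to ${\rm span}\,\sigma$, and this component has length $D_\tau/D_\sigma$. Therefore, on $F_\tau$,
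\begin{equation}\label{flux}
D_\sigma\langle y-z_\sigma,\mathbf n\rangle=D_\sigma\langle z_\tau,\mathbf n\rangle=\gamma_v^\tau D_\tau/c(R_\tau)^2 .
\end{equation}
Apply the divergence theorem, multiply by $D_\sigma$ and sum over $\sigma$. A downward jump adds a nonpositive measure to the divergence, because $x\ge R_\sigma$.
\end{proof}

For $v\in\cV$ and a unit tangent vector $\theta\in S^2$ at $v$, let $x_v(\theta)$ record the distance from $v$ to the boundary of its Voronoi cell in direction $\theta$.

\begin{lem}\label{first}
Let $\cV$ be admissible, let $\cF$ be continuous, and put $\psi=wx^{-3/2}\cF$. Then
$$\sum_{v\in\cV}\int_{S^2}\cF(x_v(\theta))\,d\theta=K^{-3/2}I_1[\psi].$$
\end{lem}

\begin{proof}
The polytope $F_{\{v\}}$ contains $v$ in its relative interior and projects radially onto the Voronoi cell. On it $|y-v|^2=Kx/c^2$. On its facet $F_\tau$, the solid angle seen from $v$ is $d\theta=\langle y-v,\mathbf n\rangle c^3(Kx)^{-3/2}dy$. Use (\ref{flux}), and add the contributions of the two ends of each edge $\tau$.
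\end{proof}

\section{Potentials on edges and triangles}

Let $\psi$ be continuous and piecewise smooth on $(0,9]$, and smooth near $6$. Put $A(P,x)=\frac1{x-P}\int_P^x\psi$. The tangent of $A(\cdot,x)$ at $P=6$ is $\ell(P,x)=m(x)+b(x)(P-6)$, where
\begin{equation}\label{mb}
\begin{gathered}
m=\int_0^1\psi\,du,\qquad b=\int_0^1(1-u)\psi'\,du,\\
m'=\int_0^1u\psi'\,du,\qquad m''=\int_0^1u^2\psi''\,du,\qquad b'=\int_0^1u(1-u)\psi''\,du .
\end{gathered}
\end{equation}
Here $\psi$ and its derivatives are evaluated at $6+u(x-6)$, and $\psi''$ is understood as a measure. We also have
\begin{equation}\label{rec}
(x-6)m'=\psi-m,\qquad (x-6)b=m-\psi(6),\qquad (x-6)b'=m'-b .
\end{equation}
For the operator $Lg=g+(x-P)\partial_xg$, it follows that
\begin{equation}\label{L}
LA=\psi,\qquad L\ell=\psi-b'(x)(P-6)^2 .
\end{equation}
Define $\omega(P,x)=A-\ell$ for $0<P\le6$, and $\omega(P,x)=0$ for $P\ge6$. Our two special functions are
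$$H=wm,\qquad h=\tfrac34wb .$$
They satisfy
\begin{equation}\label{der}
h'=\tfrac34w(b'+\varepsilon b),\qquad H'=w(m'+\varepsilon m),\qquad H''=w(m''+2\varepsilon m'+3\varepsilon^2m).
\end{equation}

For $8\le x\le9$, with the integrands evaluated at $8+u^2(x-8)$, put
$$G=\int_0^1H\,du,\qquad B=\int_0^1\big(h+(1-u^2)H'\big)du .$$
Then
\begin{gather}
G+2(x-8)G'=H,\qquad B+2(x-8)B'=h+2G',\label{ode}\\
G'=\int_0^1u^2H'\,du,\qquad B'=\int_0^1u^2\big(h'+(1-u^2)H''\big)du .\label{GB}
\end{gather}
Let $g=G(x)+B(x)(P-8)$. By (\ref{bary}) and (\ref{ode}), a triangle $\tau$ with $P_\tau=P$ and $R_\tau=R$ satisfies
\begin{equation}\label{Q}
w\sum_{v\in\tau}\gamma_v^\tau\ell(P_{\tau\setminus v},x)-g-2(x-R)\partial_xg=2(R-P)(G'-h)+2(P-8)(R-8)B' .
\end{equation}
Denote the right side, at $R=x$, by $E(P,x)$. Equivalently,
\begin{equation}\label{E}
E(P,x)=H-G+(8-P)B-(2x+8-3P)h .
\end{equation}
This is affine in $P$, with slope $3h-B=2(x-8)B'-2(G'-h)$.

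Finally, define
$$\Lambda_0(\psi)=G(9),\qquad \Lambda_1(\psi)=H(9)+16\int_0^1(h+H')(8+u^2)\,du .$$
If $\Lambda_0(\psi)=0$, then $G'(9)=H(9)/2$ and $\Lambda_1(\psi)=18\big(G'(9)+\frac89B(9)\big)$. All these objects depend linearly on $\psi$. When $\psi$ carries a subscript, we attach the same subscript to them.

\begin{lem}\label{model}
For $\cV=\cW$, the sum in Lemma \ref{first} equals $C\Lambda_0(\psi)$, with $C>0$ independent of $\cF$.
\end{lem}

\begin{proof}
Lemma \ref{div}, applied to $m(x)$ and then to $G(x)$, gives $I_1[\psi]=\frac12I_2[H]=\frac12I_3[wG]$.
\end{proof}

Put $\psi_1=wx^{-3/2}$ and $\psi_V=V\psi_1$. The sums for $\cF=1$ and $\cF=V$ are $480\pi$ and $6\pi^2K^{-3/2}$. Hence
\begin{equation}\label{star}
\psi_*=\psi_1-\psi_V/\bar V,\quad\text{where }\bar V=\frac{\pi}{80K^{3/2}},\quad\text{satisfies }\Lambda_0(\psi_*)=0 .
\end{equation}

The next lemma deals with the negative weight that occurs in an obtuse triangle.

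\begin{lem}\label{tri}
Let $f\ge0$ be convex and nonincreasing on $(0,\infty)$, and let $\tau$ be a triangle. Then $\sum_v\gamma_v^\tau f(P_{\tau\setminus v})\ge0$. If $P_\tau<\frac89R_\tau$, the sum is at least $f(\frac9{16}P_\tau)$.
\end{lem}

\begin{proof}
Let $\vartheta_1\le\vartheta_2\le\vartheta_3$ be the angles, and let $P_1\le P_2\le P_3$ belong to the opposite sides. Then $\gamma_1=\cos\vartheta_1/(2\sin\vartheta_2\sin\vartheta_3)$, and similarly for $\gamma_2,\gamma_3$. Also $P_\tau=\frac89R_\tau(1+\prod_i\cos\vartheta_i)$. If $\tau$ is not obtuse, all weights are nonnegative and $P_\tau\ge\frac89R_\tau$.

If $\tau$ is obtuse, then $\gamma_3<0$, and $\gamma_1\ge\frac12$ because $\sin\vartheta_2<\cos\vartheta_1$. The sum is therefore at least
$$f(P_2)+\gamma_1\big(f(P_1)-f(P_2)\big)\ge\tfrac12\big(f(P_1)+f(P_2)\big)\ge f\big(\tfrac12(P_1+P_2)\big).$$
It remains to note that $P_1+P_2<P_3$ and $P_1+P_2+P_3=\frac94P_\tau$.
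\end{proof}

\section{Proof of Theorem \ref{main}}

The inequality is trivial for $r\le\pi/10$ and for $r\ge r_0$. So let $t=\sin^2r/K\in(6,9)$.

\medskip\noindent{\it Step 1. The multipliers.} Put
\begin{equation}\label{psi}
\psi=\big((V-V(t))_+-\lambda V+\beta\big)\psi_1 ,
\end{equation}
where $\lambda$ and $\beta$ are determined by $\Lambda_0(\psi)=\Lambda_1(\psi)=0$. This system has a unique solution, since $\Lambda_0(\psi_V)>0$, $\Lambda_0(\psi_*)=0$ and $\Lambda_1(\psi_*)\ne0$ by (\ref{Lam}). In this section we freely use the properties (i)--(iv) of $\psi$ stated in Theorem \ref{mono} below. For a set $\cV$ of $N$ points, put
$$\cJ(\cV)=3K^{-3/2}\big(U_r(\cV)-2\pi^2\lambda\big)+4\pi\beta N .$$
If $\cV$ is admissible, then $\cJ(\cV)=K^{-3/2}I_1[\psi]$ by Lemma \ref{first}. By Lemma \ref{model}, $\cJ(\cW)=0$. We will show that $\cJ\ge0$.

For $x\le9$, define
\begin{align*}
g_1(P,x)&=\ell(P,x)+0.95\,\omega(P,x),\\
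g_2(P,x)&=\begin{cases}G(x)+B(x)(P-8),&8\le x\le9,\\ G(8)+G'(8)(x-8)+B(8)(P-8),&x\le8.\end{cases}
\end{align*}
Write $H_9=H(9)>0$ and $\kappa=-4h(9)/(3H_9)$, so that $0\le\kappa\le1.4$ by (iv). The choice of $\lambda,\beta$ and (\ref{ode}) give
\begin{equation}\label{nine}
G(9)=0,\qquad G'(9)=-\tfrac89B(9)=\tfrac12H_9,\qquad B'(9)=-\nu B(9),\qquad \nu=\tfrac{25}{18}-\tfrac23\kappa>0.45 .
\end{equation}
For $x>9$ we use rescaled potentials. With $p=9P/x$ and $e=(9/x)^{9\nu-1}<1$, put
$$g_1(P,x)=c(x)\,e\,\Gamma(p),\qquad g_2(P,x)=e\,B(9)(p-8),$$
where
$$\Gamma(p)=H_9\big\{1-\kappa(p-6)+(1-4\kappa)_+(4-p)_+\big\}.$$
The function $g_2$ is continuous. At $x=9$ we have $\frac{16}9(3h-B)=(1-4\kappa)H_9$. So (iii) shows that $g_1$ can only jump downward there.

\medskip\noindent{\it Step 2. Edges.} We claim that $Lg_1\le\psi$ whenever $0<P\le x$. For $x\le9$, (\ref{L}) and (ii) give
\begin{equation}\label{edge}
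\psi-Lg_1\ge0.05\,b'(x)(P-6)^2\ge0 .
\end{equation}
Let $x>9$ and $z=9-p\in[0,9)$. Differentiation gives
$$c\,Lg_1=e\Big\{c^2\Psi-\frac{Kx}{18}z\Gamma\Big\},\qquad \Psi=(1-\nu z)\Gamma+\frac z9(\Gamma-p\Gamma').$$

If $\kappa<\frac14$ and $p<4$, then $\Gamma\ge H_9$, $\Gamma-p\Gamma'\le5H_9$, $\nu\ge\frac{11}9$ and $z>5$. Hence $\Psi<0$. In the other cases,
$$\Psi/H_9=1-3\kappa+Zz-\nu\kappa z^2,\qquad Z=-\tfrac{23}{18}+\tfrac{13}2\kappa-2\kappa^2 .$$
For $0\le\kappa\le1.4$ we have $Z\le3.91$ and $Z\le3.31\kappa$. The concave function $12\nu(1+\kappa)$ is at least $13.1$ on this interval. Thus $Z_+^2\le12\nu\kappa(1+\kappa)$, and maximizing over $z\ge0$ gives $\Psi\le4H_9$.

Moreover, $-z\Gamma\le\kappa z(3-z)H_9\le\frac94\kappa H_9$ and $Kx<1$. Consequently
$$c\,Lg_1\le\big(4c(9)^2+0.175\big)H_9<3.61H_9 .$$
By (i), the function $c\psi=\{(1-\lambda)V-(V(t)-\beta)\}x^{-3/2}$ increases for $x\ge t$. By (\ref{rec}), (\ref{der}) and (iv), its value at $9$ is
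$$c(9)^2\big\{H_9+3H'(9)-3\varepsilon(9)H_9\big\}>3.65H_9 .$$
This proves the claim.

\medskip\noindent{\it Step 3. Triangles.} We claim that every Euclidean triangle $\tau$ with $P_\tau=P$ and $R_\tau=R\le x$ satisfies
\begin{equation}\label{two}
w(x)\sum_{v\in\tau}\gamma_v^\tau g_1(P_{\tau\setminus v},x)\ge g_2(P,x)+2(x-R)\partial_xg_2(P,x).
\end{equation}
For $x\le9$, the contribution of $\omega$ to the left side is nonnegative by (iii) and Lemma \ref{tri}.

Suppose $x\le8$. We have $G(8)=H(8)$, $3G'(8)=H'(8)$ and $B(8)=h(8)+2G'(8)$. Without $\omega$, the difference of the two sides of (\ref{two}) is
$$\big\{H(x)-H(8)-H'(8)(x-8)+(h(x)-h(8))(P-8)\big\}+2(R-P)\big(G'(8)-h(x)\big).$$
The last term is nonnegative because $h(x)\le h(8)\le G'(8)$. The expression in braces is smallest at $P=x$. There, by (ii), it equals
$$\int_x^8\big((y-x)H''(y)+(8-x)h'(y)\big)dy\ge\int_x^8(y-x)(H''+h')(y)\,dy\ge0 .$$

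Suppose $8\le x\le9$. By (ii) and (\ref{GB}), $B'\ge0$. By (iii), $G'\ge h$. So (\ref{Q}) is nonnegative unless $P<8<R$. In that case it is affine in $R$ and nonnegative at $R=8$, hence at least $\min\{0,E(P,x)\}$. Since $E(8,x)\ge0$ and $E(\frac{64}9,x)\ge0$, only $P<\frac{64}9$ remains. Then
$$E(P,x)\ge-\tfrac{16}9(3h-B)\big(4-\tfrac9{16}P\big).$$
Now $P<\frac89R$, so by Lemma \ref{tri} the function $\omega$ contributes at least $0.95\,w\,\omega(\frac9{16}P,x)$. By (iii), this proves (\ref{two}).

At $x=9$ the same argument applies if $0.95\,w\,\omega(p,9)$ is replaced by $(1-4\kappa)_+H_9(4-p)_+$. Thus (\ref{two}) holds at $x=9$ with $\Gamma$ in place of $wg_1$. For $x>9$, (\ref{nine}) gives
$$\partial_xg_2=\frac{9e}x\big\{G'(9)+B'(9)(p-8)\big\}.$$
So (\ref{two}) at $x$ is $e$ times this inequality at $9$, applied to the triangle scaled by $\sqrt{9/x}$.

\medskip\noindent{\it Step 4. Tetrahedra.} Let $\tau$ be a tetrahedron and $x=R_\tau$. As $g_2$ is affine in $P$, (\ref{bary}) gives
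$$\sum_{v\in\tau}\gamma_v^\tau g_2(P_{\tau\setminus v},x)=g_2\Big(\frac{16P_\tau-8x}9,x\Big).$$
On $[8,9]$ we have $B\le B(9)<0$. So $g_2$ is always decreasing in $P$, and the sum is at least $T(x)=g_2(\frac89x,x)$.

For $x\ge9$, $T(x)=0$. Put $S=G'+\frac89B$ on $[8,9]$. By (\ref{GB}) and (ii),
$$S'=\int_0^1u^2\Big(\frac89h'+\frac{8+u^2}9H''\Big)du\ge0 .$$
Since $S(9)=0$, we get $S\le0$. Hence $T'=S+\frac89(x-9)B'\le0$ on $[8,9]$, and $T'=S(8)\le0$ for $x<8$. Therefore $T\ge0$ everywhere.

\medskip\noindent{\it Step 5. Conclusion.} For admissible $\cV$, Lemma \ref{div} and Steps 3 and 4 give
$$2I_1[Lg_1]\ge I_2\Big[w\sum_v\gamma_v^\tau g_1\Big]\ge I_2\big[g_2+2(x-R)\partial_xg_2\big]=I_3\Big[w\sum_v\gamma_v^\tau g_2\Big]\ge0 .$$
By Step 2,
\begin{equation}\label{final}
K^{3/2}\cJ(\cV)\ge I_1[\psi-Lg_1]\ge0 .
\end{equation}
By continuity, $\cJ(\cV)\ge0$ whenever $0$ is interior to the convex hull of $\cV$.

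If $0$ is not interior, some point of $S^3$ is at distance at least $\pi/2$ from $\cV$. Its cap is disjoint from the others, so adding it changes $\cJ$ by $4\pi(\beta-V(t))<0$. After finitely many additions $0$ becomes interior. Hence $\cJ(\cV)>0$ in this case.

Since $\cJ(\cW)=0$, every set of $N$ points therefore satisfies
\begin{equation}\label{allN}
U_r(\cV)\ge U_r(\cW)+\tfrac{4\pi}3K^{3/2}\beta\,(120-N).
\end{equation}
As $\beta>0$, the inequality of the theorem follows.

Suppose equality holds in the theorem. Then $N=120$, $\cJ(\cV)=0$, and $0$ is interior to the hull. Assume that a closest pair $\sigma$ of $\cV$ has $P_\sigma<6$. All other points of $\cV$ are strictly farther from its midpoint than its two ends are. So, for all sufficiently close admissible perturbations of $\cV$, the polygon $F_\sigma$ contains a disc of fixed radius about $z_\sigma$. By (\ref{edge}) and (\ref{final}), $\cJ$ stays bounded away from $0$ along these perturbations, which is a contradiction.

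Thus all distances in $\cV$ are at least $\pi/5$. Every 120-point subset of $S^3$ with this property is congruent to $\cW$, by a theorem of Boyvalenkov and Danev \cite{BD}.\qed

\begin{proof}[Proof of Theorem \ref{gauss}]
Write $X_i=\langle v_i,\xi\rangle$, where $v_i\in S^3$ and $\xi$ is standard Gaussian in $\mathbb R^4$. For $a\le0$ the right side equals $1$. Let $a>0$. Given $|\xi|>a$, the conditional probability that $\max_iX_i\le a$ is $U_r(\{v_i\})/(2\pi^2)$, where $\cos r=a/|\xi|$. Apply Theorem \ref{main}. Strictness follows because $r\in(\pi/10,r_0)$ with positive probability.
\end{proof}

\begin{proof}[Proof of Theorem \ref{width}]
The mean width of a polytope with vertices $y_i$ is a fixed multiple of $\mathbb E\max_i\langle y_i,\xi\rangle$. Write $y_i=|y_i|v_i$ with $v_i\in S^3$, repeating vertices if necessary. Then
$$\mathbb E\max_i\langle y_i,\xi\rangle\le\mathbb E\big(\max_i\langle v_i,\xi\rangle\big)_+\le\mathbb E\max_iX_i^*$$
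by Theorem \ref{gauss}. Equality in the second step forces $\{v_i\}$ to be congruent to $\cW$. Equality in the first step then forces $y_i=v_i$ for all $i$.
\end{proof}

\section{Monotonicity properties of $H$ and $h$}

We now prove the result on which Section 4 depends.

\begin{thm}\label{mono}
Let $6<t<9$, and let $\psi$ be given by (\ref{psi}) with $\Lambda_0(\psi)=\Lambda_1(\psi)=0$.
\begin{enumerate}
\item[(i)] $0<\lambda<1$ and $0<\beta<V(t)$.
\item[(ii)] $b'>0$ and $h'\ge0$ on $(0,9]$. Almost everywhere, $H''+h'\ge0$ on $(0,8]$ and $H''+\frac89h'\ge0$ on $[8,9]$.
\item[(iii)] For $x\le9$, $\omega(\cdot,x)$ is nonnegative, convex and nonincreasing. For $8\le x\le9$ we have $G'\ge h$, $E(\frac{64}9,x)\ge0$, and
\begin{equation}\label{gain}
0.95\,w\,\omega(p,x)\ge\tfrac{16}9(3h-B)(4-p),\qquad0<p\le4 .
\end{equation}
\item[(iv)] At $x=9$ we have $H>0$, $-1.05H\le h\le0$ and $H'\ge1.1H$.
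\end{enumerate}
\end{thm}

\begin{proof}
Write $\psi=\psi_0+\chi$, where $\psi_0=\beta\psi_1-\lambda\psi_V$ and $\chi=(V-V(t))_+\psi_1$. Put $k(x)=\int_6^x\chi$. Then
$$m_\chi=\frac k{x-6},\qquad b_\chi=\frac k{(x-6)^2},\qquad h_\chi=\frac{3H_\chi}{4(x-6)} .$$
With $\eta=\lambda-\beta/\bar V$ we have $\psi_0=\beta\psi_*-\eta\psi_V$. By (\ref{star}), $\eta=G_\chi(9)/G_V(9)>0$.

\medskip\noindent{\it Step 1. The smooth part.} In this step we assume that
\begin{equation}\label{hyp}
\beta>0,\qquad0<\lambda\le\beta/V(6).
\end{equation}
This will be verified in Steps 2 and 3. It implies $\psi_0(6)\ge0$ and $\psi_0'<0$. By (\ref{a1}) and (\ref{aV}),
$$\psi_0''\ge3.67\beta x^{-7/2}\quad(x\le9),\qquad|\psi_0'|\le1.62\beta x^{-5/2}\quad(x\le6).$$
So $M=|\psi_0'(6)|\le0.0184\beta$. Also $\psi_0''\ge0.09M$ on $[6,9]$, and $\psi_0''\ge|\psi_0'|/3$ on $(0,6]$.

For $6\le x\le9$, (\ref{mb}) gives
$$b_0'\ge0.015M,\qquad m_0''\ge0.03M,\qquad|b_0|,\,|m_0'|\le M/2,\qquad m_0\ge-1.5M .$$
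For $x<6$, the function $|\psi_0'(6+u(x-6))|$ increases with $u$. Chebyshev's integral inequality then gives $b_0'\ge|b_0|/9$ and $m_0''\ge2|m_0'|/9$, and clearly $m_0\ge0$. Since $\varepsilon<0.0093$, (\ref{der}) yields
\begin{equation}\label{base}
b_0'>0,\qquad h_0'>0,\qquad H_0''>0\qquad\text{on }(0,9].
\end{equation}
This proves (ii) for $x\le t$.

For $p\le6$, the function $A_0(p,x)$ is convex in $p$, and so is $A_\chi(p,x)=k(x)/(x-p)$, which vanishes for $x\le t$. This gives the first assertion of (iii).

Let $8\le x\le9$ and $p\le4$. Since $(6-p)^2\ge(4-p)(9-p)$,
$$w\,\omega_\chi=\frac43h_\chi\frac{(6-p)^2}{x-p}\ge\frac43h_\chi(4-p).$$
By the Hermite--Genocchi formula, $6\omega_0/(6-p)^2$ is an average of $\psi_0''$ over convex combinations of $p,6,6,x$. Hence $\omega_0(p,x)\ge\frac{3.67}{3.75}\beta\,\omega^\circ(p)$, where $\omega^\circ$ is the function $\omega(\cdot,9)$ belonging to $y^{-3/2}$. By (\ref{om}),
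\begin{equation}\label{omega}
w\,\omega(p,x)\ge\big(\tfrac43h_\chi(x)+0.0129\beta\big)(4-p).
\end{equation}

\medskip\noindent{\it Step 2. The case $8\le t<9$.} On $(t,9]$, the function $y^{5/2}\chi'(y)$ is positive and increasing by (\ref{a1}) and (\ref{aV}). Hence $\chi'(y)\le1.35\chi'(y')$ for $t<y\le y'\le9$. For $t<x\le9$ we have $x-6\ge3(x-t)$, and so
$$(x-6)k'\ge3k,\qquad2k'\le0.9(x-6)k''.$$
It follows that $b_\chi',m_\chi',m_\chi''\ge0$. Therefore $h_\chi$ is nondecreasing, and $H_\chi$ is convex on $[8,9]$ with $H_\chi(8)=0$. Also
$$k(9)-0.6k'(9)=\int_t^9(8.4-y)\chi'(y)\,dy\le0,$$
because $1.35\cdot0.08<0.18$.

Put $H^\circ=H_\chi(9)$ and $G^\circ=G_\chi(9)$. We obtain
$$G_\chi\le\tfrac13H_\chi,\qquad H_\chi(x)\le(x-8)H^\circ,\qquad H_\chi'(9)\ge\tfrac43H^\circ,\qquad\tfrac12H^\circ\le\int_0^1H_\chi'(8+u^2)\,du\le H^\circ .$$
Since $\frac14H_\chi\le h_\chi\le\frac38H_\chi$, this gives $9H^\circ+4G^\circ\le\Lambda_1(\chi)\le17H^\circ+6G^\circ$. The equation $\Lambda_1(\psi)=0$ reads $-\Lambda_1(\psi_*)\beta=\Lambda_1(\chi)-\eta\Lambda_1(\psi_V)$. By (\ref{Lam}),
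\begin{equation}\label{beta}
H^\circ\le0.0209\beta,\qquad\beta\le91.9H^\circ+25.3G^\circ\le101H^\circ,\qquad\eta\le\frac{G^\circ}{1.176}\le0.006\beta .
\end{equation}
So $0<\lambda\le0.0572\beta$, and (\ref{hyp}) holds. Next, $\chi\le(V(9)-V(8))\psi_1(8)<0.223$ on $[8,9]$. This gives $H^\circ<0.081$ and $\beta<8.2$, which proves (i). Assertion (ii) follows from (\ref{base}) and the properties of $b_\chi,h_\chi,H_\chi$.

At $x=9$, the table in the Appendix and (\ref{beta}) give
\begin{align*}
h&\le\tfrac14H^\circ-0.005289\beta<0,\\
1.05H+h&\ge1.3H^\circ-0.00918\beta-1.262\eta\ge0.456H^\circ-1.306G^\circ>0,\\
H'-1.1H&\ge0.23H^\circ-0.00115\beta>0 .
\end{align*}
This proves (iv).

Let $8\le x\le9$. By (\ref{GB}), the table and (\ref{second}),
$$G_0'-h_0\ge0.00324\beta,\qquad B_0'\le0.00033\beta .$$
For $x>8$ we have $G_\chi'\ge H_\chi/(3(x-8))\ge h_\chi$, by (\ref{ode}). Hence $G'\ge h$ on $[8,9]$. As $B_\chi\ge0$, (\ref{E}) gives
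$$E_\chi(\tfrac{64}9,x)\ge\Big(\frac23-\frac{3x-20}{2(x-6)}\Big)H_\chi\ge-\frac12H_\chi\ge-0.0105\beta(x-8).$$
By (\ref{Q}), $E_0(\frac{64}9,x)\ge0.0057\beta+0.0058\beta(x-8)$. So $E(\frac{64}9,x)>0$.

Finally, $3h_0-B_0\le-0.0058\beta$ and $h_\chi\le H^\circ/4\le0.00523\beta$. Therefore
\begin{equation}\label{slope}
\tfrac{16}9(3h-B)\le\tfrac{16}3h_\chi-0.0103\beta\le0.95\big(\tfrac43h_\chi+0.0129\beta\big).
\end{equation}
Together with (\ref{omega}), this proves (\ref{gain}).

\medskip\noindent{\it Step 3. The case $6<t<8$, for $8\le x\le9$.} Put $\mu=1-\lambda$ and $\zeta=V(t)-\beta$. Then
$$\psi=\mu\psi_V-\zeta\psi_1+(V(t)-V)_+\psi_1 .$$
Let $a_1(t)$ be the value of the last term at $6$, and let $a_0(t)$ be its integral over $[6,8]$. For $x\ge8$,
$$m=\mu m_V-\zeta m_1+\frac{a_0}{x-6},\qquad b=\mu b_V-\zeta b_1+\frac{a_0}{(x-6)^2}-\frac{a_1}{x-6}.$$
The two equations $\Lambda_0=\Lambda_1=0$ involve only $x\ge8$. So $\mu$, $\zeta$, and the restrictions of $m$ and $b$ to $[8,9]$ are linear functions of $(a_0,a_1)$. This remains true for $t=8$. Both $a_0$ and $a_0/a_1$ increase with $t$. Hence
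\begin{equation}\label{mix}
(a_0(t),a_1(t))=s\,(a_0(8),a_1(8))+s'(0,1),\qquad0<s<1,\quad s'\ge0 .
\end{equation}

Use a tilde for the quantities belonging to $(a_0,a_1)=(0,1)$. By (\ref{star}) and (\ref{Lam}), $\tilde\mu=\tilde\zeta/\bar V$ and
$$\tilde H=-\tilde\zeta H_*,\qquad\tilde h=-\tilde\zeta h_*-\frac{3w}{4(x-6)},\qquad\tilde\zeta=\frac{12}{-\Lambda_1(\psi_*)}\int_0^1\frac{w(8+u^2)}{2+u^2}\,du\in[29.7,30.6].$$
The table and (\ref{second}) give, on $[8,9]$,
$$\tilde b'>0,\qquad0.068\le\tilde h'\le0.21,\qquad-0.034\le\tilde H''\le0,\qquad\tilde H'>0,\qquad\tilde h\le-0.108 .$$
Thus $\tilde H''+\frac89\tilde h'>0$ and $0\le\tilde B'\le0.07<\tilde G'-\tilde h$. Consequently $3\tilde h-\tilde B\le0$ and $\tilde E(\frac{64}9,x)\ge0$. At $x=9$, we have $\tilde H>0$, $\tilde H'>1.4\tilde H$ and
$$1.05\tilde H+\tilde h\ge0.00917\tilde\zeta-0.2701>0 .$$
By (\ref{mix}) and Step 2, we obtain (ii) on $[8,9]$, (iv), and the inequalities $G'\ge h$ and $E(\frac{64}9,x)\ge0$. We also obtain $\mu,\zeta>0$.

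Use the superscript $(8)$ for quantities belonging to $t=8$. Put
$$s''=s'/\psi_1(6)=V(t)-V(6)-s\big(V(8)-V(6)\big)\le(1-s)\big(V(8)-V(6)\big).$$
Since $\tilde\zeta\psi_1(6)\le2.19$,
$$\beta-s\beta^{(8)}=V(t)-sV(8)-s'\tilde\zeta\ge(1-s)V(6)-1.19s''\ge0 .$$
So $\beta>0$, and $\lambda=\beta/\bar V+\eta>0$. This proves (i). Also
$$\psi(6)=s\psi^{(8)}(6)+s'\big(1-\tilde\zeta\psi_*(6)\big)>0,$$
so (\ref{hyp}) holds.

We have $3h-B\le s(3h-B)^{(8)}$, $h_\chi\ge h_\chi^{(8)}\ge0$ and $\beta\ge s\beta^{(8)}$. Hence (\ref{gain}) follows from (\ref{omega}) and from (\ref{slope}) for $t=8$. For later use, note that $\zeta^{(8)}<V(8)<2.8(V(8)-V(6))$, and therefore
\begin{equation}\label{zeta}
\zeta\le2.8\big(V(t)-V(6)\big)\le2.8(t-6)V'(t).
\end{equation}

\medskip\noindent{\it Step 4. The case $6<t<x\le8$.} Only (ii) remains to be proved in this range. Put $\theta=(t-6)/(x-6)$. On $(6,t)$ we have $\psi'\ge-M$ and $\psi''\ge0.09M$. At $t$, the derivative $\psi'$ jumps upward by
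$$J=V'(t)\psi_1(t)=\frac{3w(t)^2}{2t}\ge0.214 .$$
Moreover $M\le0.0184V(8)\le2.1J$. On $(t,x)$ we have $\psi'>0$, and by (\ref{a1}) and (\ref{zeta}),
$$\psi''\ge-\zeta\psi_1''\ge-0.292(t-6)J\ge-0.584\,\theta J .$$
Since $x-6\le2$, (\ref{mb}) gives
\begin{align*}
b'&\ge0.015M\theta^2+\tfrac12J\theta(1-\theta)-0.584\,\theta J\,\tfrac16(1-\theta)^2(1+2\theta)\ge0.015M\theta,\\
m''+\tfrac34b'&=\int_0^1\tfrac14u(3+u)\psi''\,du\ge\big(\tfrac38-0.584\cdot\tfrac{11}{24}\big)J\theta\ge0.1J\theta .
\end{align*}
Also $b\ge-M\theta$, $m'\ge-M\theta/2$ and $m\ge-2M\theta$. By (\ref{der}), $h'>0$ and
$$(H''+h')/w\ge0.1J\theta-0.017M\theta>0 .$$
This completes the proof.
\end{proof}

\section{Some remarks}

\subsection{Moments and signal sets}

Integrating Theorem \ref{main} over $r$ gives the usual form of a moment theorem. For every bounded nondecreasing $f$, the set $\cW$ minimizes $\int_{S^3}f({\rm dist}(y,\cV))\,dy$ among sets of 120 points.

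Suppose that 120 equiprobable signals $av_i$, with $a>0$ and $v_i\in S^3$, are sent through standard Gaussian noise in $\mathbb R^4$. The probability of correct maximum-likelihood decoding is $\frac1{120}e^{-a^2/2}\,\mathbb E\exp(a\max_iX_i)$, where $X_i=\langle v_i,\xi\rangle$; see \cite{M1}. By Theorem \ref{gauss}, the 600-cell is the unique optimal signal set for every $a>0$.

\subsection{The maximal mean width}

For $\cF=x^{3/2}$, Lemma \ref{first} becomes
$$\int_{S^3}\max_{v\in\cV}\langle y,v\rangle\,dy=\frac13\sum_{\{v,v'\}}|v-v'|\,\alpha_{vv'},$$
where $\alpha_{vv'}$ is the area of the common face of the two Voronoi cells. This is the counterpart of the formula in \cite[Theorem 3.3]{SHL}. The 600-cell has 720 edges of length $(\sqrt5-1)/2$, each with $\alpha_{vv'}=2\pi-5\arccos\frac13$. So the maximum in Theorem \ref{width} is
$$\frac{120(\sqrt5-1)}{\pi^2}\Big(2\pi-5\arccos\frac13\Big)\approx1.9295 .$$

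\subsection{Other numbers of caps}

Inequality (\ref{allN}) holds for every $N$, but we claim that it is sharp only for $N=120$. The formulas of Section 2 extend to all dimensions. The estimates of Section 5 use the edge length of the 600-cell, and we have not established them in any other case.

\section{Appendix}

\subsection{The functions $\psi_1$ and $\psi_V$}

Put $q=Kx$ and $\rho=\arcsin\sqrt q$. Then $V=\frac32K^{-3/2}(\rho-\sin\rho\cos\rho)$. Primitives of $\psi_1$ and $\psi_V$ are $-2c/\sqrt x$ and $-3\rho\cot\rho/K$. To the digits shown,
\begin{gather*}
K=0.01591525,\quad\bar V=19.5587,\quad V(6)=15.141,\quad V(8)=23.556,\quad V(9)=28.258,\\
w(8)=1.07047,\quad w(9)=1.08036,\quad\varepsilon(8)=0.009119,\quad\varepsilon(9)=0.009288,\\
\psi_1(6)=0.071543,\quad\psi_1(8)=0.047308,\quad\psi_*(6)=0.01616 .
\end{gather*}
We have
$$-x^{5/2}\psi_1'=w(\tfrac32-\varepsilon x),\qquad x^2\psi_1''=\psi_1(\tfrac{15}4-3\varepsilon x+3\varepsilon^2x^2).$$
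From these formulas and the binomial series of $w$ we get, on $(0,9]$,
\begin{equation}\label{a1}
\begin{gathered}
-x^{5/2}\psi_1'\text{ is positive and increasing, and at most $1.522$ for }x\le6,\\
3.75\,x^{-7/2}\le\psi_1''\le3.75\,x^{-2}\psi_1,\qquad\psi_1'''<0 .
\end{gathered}
\end{equation}
The series $\psi_V={}_2F_1(1,2;\frac52;q)=1+\frac45q+\frac{24}{35}q^2+\cdots$ has positive coefficients. Thus
\begin{equation}\label{aV}
\text{all derivatives of $\psi_V$ are positive},\qquad\psi_V'(6)<0.0152,\qquad\psi_V''(9)<0.00053 .
\end{equation}

\subsection{Values at $8$ and $9$}

The following values come from the primitives above, (\ref{rec}), the identity $(x-6)m''=\psi'-2m'$, and (\ref{der}). Each is correct to one unit in the last place.
\begin{center}
\begin{tabular}{c|rrrrrrrr}
$10^3\psi_*$&$m$&$b$&$m'$&$b'$&$m''$&$H$&$h$&$H'$\\\hline
$x=8$&$1.815$&$-7.172$&$-5.742$&$0.715$&$1.112$&$1.943$&$-5.758$&$-6.129$\\
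$x=9$&$-3.426$&$-6.529$&$-4.791$&$0.579$&$0.812$&$-3.702$&$-5.290$&$-5.210$
\end{tabular}

\medskip
\begin{tabular}{c|rrr}
$\psi_V$&$H$&$h$&$H'$\\\hline
$x=8$&$1.1761$&$0.00619$&$0.01915$\\
$x=9$&$1.1955$&$0.00631$&$0.01979$
\end{tabular}
\end{center}
By (\ref{a1}) and (\ref{aV}), $\psi_*'<0<\psi_*''$ and $\psi_*'''<0$ on $[6,9]$. So, by (\ref{mb}), the first five functions in the upper table are monotone on $[8,9]$. Inserting their ranges into (\ref{der}) gives
\begin{equation}\label{second}
0.41\le10^3h_*'\le0.533,\qquad0.75\le10^3H_*''\le1.11\qquad\text{on }[8,9].
\end{equation}
The functions in the lower table are increasing. By (\ref{second}),
$$1.16\,u^2\le10^3\big\{(h_*+H_*')(8+u^2)-(h_*+H_*')(8)\big\}\le1.643\,u^2 .$$
Integrating over $u\in[0,1]$ and using the tables, we conclude that
\begin{equation}\label{Lam}
0.185\le-\Lambda_1(\psi_*)\le0.188,\qquad1.176\le\Lambda_0(\psi_V)\le1.196,\qquad1.60\le\Lambda_1(\psi_V)\le1.62 .
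\end{equation}

\subsection{A lower bound for $\omega^\circ$}

For $\psi(y)=y^{-3/2}$ we have $A(p,9)=2/\big(3\sqrt p(\sqrt p+3)\big)$. Hence $\omega^\circ(3)=0.013297\ldots$ and $(\omega^\circ)'(3)=-0.012485\ldots$. Since $\omega^\circ$ is convex, it lies above its tangent at $3$. Therefore
\begin{equation}\label{om}
\omega^\circ(p)\ge0.01248\,(4-p),\qquad0<p\le4 .
\end{equation}

\end{document}
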